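\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\NS}{\mathbb{S}}
\newcommand{\Engel}{\mathfrak{E}}
\newcommand{\Flags}{\mathfrak{F}}
\newcommand{\SW}{\mathcal{W}}
\newcommand{\SD}{\mathcal{D}}
\newcommand{\SE}{\mathcal{E}}
\newcommand{\SF}{\mathcal{F}}
\newcommand{\SY}{\mathcal{Y}}
\newcommand{\SU}{\mathcal{U}}
\newcommand{\Op}{\mathcal{O}p}
\newcommand{\Fr}{\mathsf{F}}
\newcommand{\jet}{\mathfrak{j}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Rot}{\operatorname{Rot}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{lemma}[proposition]{Lemma}
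\newtheorem{corollary}[proposition]{Corollary}

\begin{document}

\title{The complete $h$--principle for Engel structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 58A30, 53A40, 53D35.}

\begin{abstract}
We show that, on every smooth $4$--manifold, the inclusion of the space of Engel structures into the space of formal Engel structures is a weak homotopy equivalence. This $h$--principle is relative and $C^0$--dense, and it also holds along foliations. In particular, formally homotopic Engel structures are homotopic, with no looseness or overtwistedness assumption.
\end{abstract}

\maketitle

\section{Introduction}

This section recalls the classification problem for Engel structures and what is known about it, and then states its solution. Manifolds have no boundary and need not be compact.

\subsection{Motivation}

An \textbf{Engel structure} on a $4$--manifold $M$ is a plane field $\SD$ such that $\SE=[\SD,\SD]$ has rank $3$ and $[\SE,\SE]=TM$. The bracket $\SE\times\SE\to TM/\SE$ has a one--dimensional kernel $\SW$, which lies in $\SD$. Two bundles of the resulting flag are canonically oriented: $\SE$ by $(X,Y,[X,Y])$, where $X,Y$ frame $\SD$, and $TM/\SW$ by $(U,U',[U,U'])$, where $U,U'$ frame $\SE/\SW$.

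Accordingly, a \textbf{formal Engel structure} is a full flag $\SW\subset\SD\subset\SE\subset TM$ together with orientations of $\SE$ and $TM/\SW$. Up to a contractible choice, this is the definition used in \cite{CPP,PV}. (The 2015 preprint of \cite{CPPP} records only the first orientation; a classification needs both.) We write $\Engel(M)$ and $\Flags(M)$ for the spaces of genuine and formal Engel structures, with the compact--open $C^\infty$--topology, and
$$i:\Engel(M)\longrightarrow\Flags(M)$$
for the inclusion.

For open manifolds, $i$ is a weak homotopy equivalence by M.~Gromov's theorem \cite{Gr}. Y.~Eliashberg and N.~Mishachev asked whether the $h$--principle also holds on closed manifolds \cite[Intrigue F2]{EM}. The neighbouring geometries suggest opposite answers. Even--contact structures are classified by their formal data \cite{McD}, whereas contact structures are not \cite{Be}, unless one restricts to the overtwisted ones \cite{El,BEM}.

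T.~Vogel \cite{Vo} constructed an Engel structure on every parallelizable $4$--manifold. R.~Casals, J.L.~P\'erez, \'A.~del Pino and F.~Presas \cite{CPPP} then proved that $i$ is surjective on all homotopy groups, and J.~Taylor \cite{Ta} that it has a section up to homotopy. Injectivity has been established within two subclasses. Casals, del Pino and Presas \cite{CPP} classified the \emph{loose} families, extending work of del Pino on prolongations \cite{dP}. Del Pino and Vogel \cite{PV} proved a relative and parametric $h$--principle for structures containing a fixed \emph{overtwisted} disc. They single out, as the main open question of the subject, whether $i$ itself is a homotopy equivalence, and they also ask how the two subclasses are related.

\subsection{Statement of the results}

Our main result is that no subclass is needed.

\begin{theorem}\label{thm:main}
For every $4$--manifold $M$, the inclusion $i:\Engel(M)\longrightarrow\Flags(M)$ is a weak homotopy equivalence.
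\end{theorem}

Thus, up to homotopy, tight contact structures have no Engel counterpart:

\begin{corollary}\label{cor:tight}
Two Engel structures on a closed connected $4$--manifold are homotopic through Engel structures if and only if they are formally homotopic. Every Engel structure on it is Engel homotopic to an overtwisted one, and also to a loose one.
\end{corollary}

Theorem \ref{thm:main} follows from a more precise statement. Let $\SF$ be a smooth $4$--dimensional foliation of a Riemannian manifold $V$. A \textbf{foliated Engel structure} is a plane field in $T\SF$ that is Engel on each leaf. Formal foliated Engel structures are defined as above, with $T\SF$ in place of $TM$. As usual, $\Op(P)$ is an unspecified open neighbourhood of $P$.

\begin{theorem}\label{thm:folia}
Let $P\subseteq V$ be closed and let $\delta:V\to(0,\infty)$ be continuous. Let $(\SW_0,\SD_0,\SE_0)$ be a formal foliated Engel structure that is genuine on $\Op(P)$. Then there is a homotopy $(\SW_s,\SD_s,\SE_s)$, $s\in[0,1]$, of formal foliated Engel structures such that:
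\begin{itemize}
\item[a.] it is constant on $\Op(P)$,
\item[b.] $(\SW_1,\SD_1,\SE_1)$ is genuine,
\item[c.] $\dist(\SD_s,\SD_0)<\delta$ for all $s$.
\end{itemize}
\end{theorem}

Property (c) yields an approximation theorem.

\begin{corollary}\label{cor:dense}
A plane field on a $4$--manifold can be uniformly approximated by Engel structures if and only if it is the plane field of a formal Engel structure.
\end{corollary}

The line field $\SW$ cannot be controlled in the same way; see Subsection \ref{ssec:sharp}.

\subsection{Structure of the paper}

As in \cite{CPPP,CPP}, we fix a line field $\SY\subset\SD$ and regard $\SD$ as a family of convex curves, one for each orbit of $\SY$. Such curves are flexible once they contain enough loops \cite{Li,Sa}, and this is the mechanism of \cite{CPP}. However, a short convex arc cannot acquire a loop while its end frames are fixed. This is why the presence of loops is a hypothesis there.

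The new observation is that the end frames are fixed only as long as the holonomy of $\SY$ is. A rapidly oscillating shear is $C^0$--small, but its derivative is not. Inserting one in the holonomy moves the end frames of the individual curves, subject only to the constraint that they do not move \emph{on average}. This constraint, of the kind familiar from convex integration \cite{Gr}, is weak enough to allow a loop on every curve.

Section \ref{sec:prelim} sets up the language and the operations on curves. Sliding and spreading loops go back to J.~Little and N.~Saldanha \cite{Li,Sa}. The grafting of circles is taken from Saldanha and P.~Z\"uhlke \cite{Sa,SZ}, and it has been used in Engel geometry in \cite{FPZ}. We prove the versions that we need.

Section \ref{sec:model} is the core of the article: it creates a loop on every orbit of a periodic model. Section \ref{sec:fill} transplants the model and solves the extension problem in a flowbox. Section \ref{sec:red} reduces the global problem to that one, and Section \ref{sec:proof} concludes. No earlier $h$--principle is used in the proofs of Theorems \ref{thm:main} and \ref{thm:folia}.

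\section{Preliminaries on Convex Curves and Engel Structures}\label{sec:prelim}

We first translate the problem into one about families of curves. We then describe how to move loops along a curve, and how to produce them from arcs of a particular shape.

\subsection{Convex curves}\label{ssec:curves}

Let $G=GL^+_3(\R)$. The \textbf{frame} of a $C^2$--curve $X:I\to\R^3$ is the matrix $\Fr(X)=(X,\dot X,\ddot X)$, and $X$ is \textbf{convex} if $\Fr(X)$ takes values in $G$. Convexity is preserved by the action of $G$, by multiplication by positive functions and by increasing reparametrizations.

A \textbf{formal curve} is a continuous map $A:I\to G$. Its underlying curve is $X=Ae_1$, and we call $A$ convex wherever $A=\Fr(X)$. Families and homotopies of curves are always understood to have continuous frames. No differentiability in the parameters is required unless stated.

Formal curves with matching end values can be concatenated, and this preserves convexity. A formal curve on $[a,b']$ is brought to the interval $[a,b]$ by the rule
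\begin{equation}\label{eq:repar}
A\longmapsto (A\circ h)\begin{pmatrix}1&0&0\\0&\dot h&\ddot h\\0&0&\dot h^2\end{pmatrix}.
\end{equation}
Here $h:[a,b]\to[a,b']$ is the unique diffeomorphism with $\dot h=\exp(\lambda(t-a)^2(b-t)^2)$ for some $\lambda\in\R$. This rule preserves convexity and end values. It is continuous in $b'$, and it is the identity for $b'=b$.

A curve $(1,c(\theta))$ in $\R\times\C=\R^3$ is convex if $c'=i\rho e^{i\theta}$ with $\rho>0$ smooth. We call $\rho$ its \textbf{density}. We will use the following fact:
\begin{itemize}
\item[$(*)$] If $\Theta$ is an open interval of length greater than $\pi$, every complex number equals $\int\beta e^{i\theta}d\theta$ for some smooth $\beta\geq0$ with compact support in $\Theta$.
\end{itemize}
Indeed, these integrals form a convex cone, and the cone is dense in $\C$.

\subsection{Marked structures}

Let $\SF$ have codimension $q$, and let $\SY\subset T\SF$ be a smooth line field. A \textbf{box} is a chart $Z\times I$, with $Z\subseteq\R^3\times\R^q$ open and coordinates $(z,t)=(p,y,t)$, in which $\SF=\{y=\mathrm{const}\}$ and $\SY=\langle\partial_t\rangle$.

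In a box, a plane field $\SY\subset\SD\subset T\SF$ reads $\SD=\langle\partial_t,X\rangle$ with $X$ tangent to $\R^3$. It is thus a family of curves $[X_z]$ in $\R\mathbb{P}^2$. A change of box acts on each curve by a reparametrization and a single projective transformation. Since $[\partial_t,X]=\dot X$ and $[\partial_t,\dot X]=\ddot X$, a smooth $\SD$ is Engel with $\SW\neq\SY$ exactly where $\det\Fr(X)\neq0$; compare \cite{CPPP}. We call a $2$--jet of a curve in $\R\mathbb{P}^2$ \emph{nondegenerate} if it satisfies this inequality.

\begin{definition}
A \textbf{marked structure} is a pair $(\SY,\jet)$, where $\SY\subset T\SF$ is a smooth line field and $\jet$ is a continuous field of nondegenerate $2$--jets along $\SY$ of sections of $\mathbb{P}(T\SF/\SY)$. The $0$--jet part of $\jet$ is a plane field $\SD\supset\SY$. The structure is \textbf{holonomic} on an open set if there $\jet$ is the $2$--jet of $\SD$ along $\SY$. A homotopy of marked structures is \textbf{$\delta$--small} if both $\SY$ and $\SD$ stay within $\delta$ of their initial values.
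\end{definition}

A family of formal curves $A:Z\times I\to G$ defines a marked structure, which is holonomic where $A$ is convex. Conversely, on a simply connected box we can lift $\jet$ to jets of curves in the unit sphere. After possibly reflecting a coordinate, this represents $\jet$ by a family $A$ that is convex wherever $\jet$ is holonomic.

\begin{lemma}\label{lem:marked}
In the setting of Theorem \ref{thm:folia}, there is a marked structure with plane field $\SD_0$, holonomic on $\Op(P)$, with the following property. If it admits a $\delta/2$--small homotopy, constant on $\Op(P)$, to a holonomic marked structure, then the conclusion of Theorem \ref{thm:folia} holds.
\end{lemma}
\begin{proof}
A marked structure, together with a complement $\SW$ of $\SY$ in $\SD$, determines a continuous formal Engel structure. Namely, if $(X,X_1,X_2)$ represents $\jet$ in a box, set $\SE=\langle\partial_t,X,X_1\rangle$. Orient $\SE$ by $(\partial_t,X,X_1)$ and $T\SF/\SW$ by $(\partial_t,X_1,X_2)$. These data do not depend on the box or on the representative. For a genuine Engel structure with kernel $\SW$, they are the canonical ones.

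The jets inducing given data at a point form a contractible set: in an affine chart, the velocity ranges over an open ray and the acceleration over an open half--plane. Choose a complement $\SY_0$ of $\SW_0$ in $\SD_0$. Then the jet of $\SD_0$ on $\Op(P)$ extends to a field $\jet_0$ that induces the given formal structure.

Suppose that $(\SY_s,\jet_s)$ is a homotopy as in the statement. Mollification in a box approximates a family of convex curves together with its frames. Applying it with cut--offs in a locally finite family of boxes away from $P$, we may assume that $\SD_1$ is smooth, and hence Engel.

The complements of $\SY_s$ in $\SD_s$ form a bundle of affine lines over $V\times[0,1]$. Choose a section $\SW_s$ that equals $\SW_0$ for $s=0$ and on $\Op(P)$, and equals the kernel of $[\SD_1,\SD_1]$ for $s=1$. This gives a continuous homotopy of formal Engel structures, which we smooth relative to its ends and to $\Op(P)$.
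\end{proof}

Near a transversal, holonomicity is easy to achieve.

\begin{lemma}\label{lem:slice}
Let $A:Z\times I\to G$ be convex near a closed set $P$, and let $S\subset Z\times\{t_0\}$ be compact. There is an arbitrarily $C^0$--small homotopy of $A$, constant near $P$ and supported in an arbitrarily small neighbourhood of $S$, after which $A$ is convex near $P\cup S$.
\end{lemma}
\begin{proof}
Assume that $t_0=0$. Choose $\psi:Z\to[0,1]$ equal to $1$ near $\{z:(z,0)\in P\}$, and such that $A$ is convex near $\operatorname{supp}\psi\times\{0\}$. Set
$$\widetilde X(z,t)=\psi(z)X(z,t)+(1-\psi(z))\,A(z,0)\,(1,t,t^2/2)^T.$$
On a thin neighbourhood of $S$ the frame $\widetilde A=\Fr(\widetilde X)$ is defined and continuous, and it agrees with $A$ both at $t=0$ and near $P$. Take $A+s\beta(\widetilde A-A)$, where $\beta$ is a cut--off function equal to $1$ near $S$ and with sufficiently thin support.
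\end{proof}

\subsection{Loops}

For $r>0$ and $\omega=2\pi/r$, put
$$\Lambda_r(t)=\begin{pmatrix}1&0&0\\ \omega^{-1}\sin\omega t&\cos\omega t&-\omega\sin\omega t\\ \omega^{-2}(1-\cos\omega t)&\omega^{-1}\sin\omega t&\cos\omega t\end{pmatrix}.$$
This is a convex formal curve, and it is also a one--parameter subgroup of $G$ of period $r$. We say that $A$ has a \textbf{loop} on $[u,u+r]$ if $A(t)=A(u)\Lambda_r(t-u)$ there. For a convex curve, this means that $X'''=-\omega^2X'$ on that interval. Loops are preserved by $G$ and by increasing affine changes of time.

The next lemma turns loops that are defined locally in the parameter into a single global one.

\begin{lemma}\label{lem:gather}
Let $X_z:[a,b]\to\R^3$ be a family of convex curves over a manifold $Z$, and let $C\subseteq Z$ be compact. Suppose given finitely many open sets $U_j$ covering $C$ and intervals $J_j=[u_j,u_j']\subset(a,b)$. Assume that the sets $U_j\times J_j$ are pairwise disjoint, and that $X_z$ has a loop on $[u_j,u_j+r_j]\subsetneq J_j$ for all $z\in U_j$.

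Then, for all small $r>0$, there is a homotopy of convex families after which $X_z$ has a loop on $[b-r,b]$ for all $z\in C$. It has compact support in $Z\times(a,b]$, it fixes the frames at $b$, and it consists of two parts:
\begin{itemize}
\item[1.] The first is supported in $\bigcup U_j\times J_j$, where it moves $X_z(t)$ by at most $3\diam X_z(J_j)$, for every norm on $\R^3$.
\item[2.] The second moves $X_z(t)$ by $O(r)$, uniformly in $(z,t)$.
\end{itemize}
\end{lemma}
\begin{proof}
Write $A=\Fr(X)$. Choose cut--offs $\chi_j,\chi_j'$ with compact support in $U_j$, such that $\chi_j'=1$ on $\operatorname{supp}\chi_j$ and the sets $\{\chi_j=1\}$ cover $C$. Let $r<\min r_j$.

\emph{Shrinking.} At time $s$, replace the $j$--th loop by $A(u_j)\Lambda_{r'}(t-u_j)$ on $[u_j,u_j+r']$, where $r'=(1-s\chi_j')r_j+s\chi_j'r$. Stretch the rest of $A|_{J_j}$ over $[u_j+r',u_j']$ using \eqref{eq:repar}.

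With $\omega_j=2\pi/r_j$, the vectors $2\dot X(u_j)/\omega_j$ and $2\ddot X(u_j)/\omega_j^2$ are chords of the original loop. Hence the new loop lies within $\frac32\diam X_z(J_j)$ of $X_z(u_j)$, which proves (1). Over the support of the homotopy, the resulting curves satisfy
\begin{equation}\label{eq:bounds}
|\dot X|\leq K,\qquad|\ddot X|\leq K/r,
\end{equation}
with $K$ independent of $r$.

\emph{Sliding.} If $A$ has a loop on $[u,u+r]$ and $v\in[u,b-r]$, define
$$A^v(t)=\begin{cases}A(t+r),&t\in[u,v],\\ A(v+r)\Lambda_r(t-v),&t\in[v,v+r],\\ A(t),&\text{otherwise.}\end{cases}$$
This is a path of convex curves with $A^u=A$, and $A^{b-r}$ has a loop on $[b-r,b]$. By the formula for $\Lambda_r$, sliding preserves \eqref{eq:bounds} up to multiplying $K$ by a universal constant, and it moves the underlying curve by $O(Kr)$.

If $A$ already has a loop on $[b-r,b]$, then so does each $A^v$. This is clear when $v+r\leq b-r$. Otherwise, $A(v+r)\Lambda_r(t-v)=A(b)\Lambda_r(t-b)$ by the group property.

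Now slide the $j$--th loop to $v=u_j+s\chi_j(z)(b-r-u_j)$, for one $j$ at a time, in order of decreasing $u_j$. By the disjointness assumption, each loop is still intact when its turn comes. For each $z\in C$, some loop reaches $[b-r,b]$, and the later slides leave a loop there.
\end{proof}

\subsection{Grafting}

Consider the two convex circles $\nu_\pm(v)=(\cos v,\pm\sin v,\pm1)$. A smooth convex arc $\Gamma:J\to\R^3$ is \textbf{graftable} if, for some $g\in G$, the arc $g\Gamma$ has the form $\lambda(t)\nu_+(v(t))$ near its initial point and $\lambda(t)\nu_-(v(t))$ near its final point, with $\lambda>0$ and $\dot v>0$.

\begin{lemma}\label{lem:kappa}
There is a graftable arc $(1,\kappa(\theta))$, $|\theta|\leq2\pi/3$, with $\kappa'=i\rho_\kappa e^{i\theta}$ and $\rho_\kappa>0$.
\end{lemma}
\begin{proof}
For $|v|<\pi/2$, the circle $\nu_\pm$ is a positive multiple of $(1,\pm(\tan v+i\sec v))$. This plane curve has tangent direction $\pm(1+i\sin v)$. The upper branch therefore has a point with direction $e^{-i\pi/6}=ie^{-2\pi i/3}$, and the lower branch has one with direction $-e^{i\pi/6}=ie^{2\pi i/3}$.

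The germs at these two points prescribe $\rho_\kappa$ near the ends. Extend it to a positive function. Then use $(*)$ to correct it, so that the arc starting at the first point ends at the second.
\end{proof}

\begin{lemma}\label{lem:graft}
Let $\Gamma_0:J\to\R^3$ be graftable. There are a non--zero linear form $\ell$, an interval $J'\subset J$, and a smooth homotopy $\Gamma_s:J\to\R^3\setminus\{0\}$, $s\in[0,1]$, constant near $\partial J$, such that:
\begin{itemize}
\item[a.] $\Gamma_s$ is convex for $s<1$.
\item[b.] For each $t$, the sign $(+,0$ or $-)$ of $\ell(\Gamma_s(t))$ is independent of $s$.
\item[c.] $\Gamma_1$ is constant on $J'$. For $s<1$ close to $1$, the arc $\Gamma_s$ has a loop on a fixed proper initial subinterval of $J'$.
\end{itemize}
\end{lemma}
\begin{proof}
Assume that $g=\Id$, and let $\ell$ be the third coordinate. Let $J_\pm$ be disjoint end intervals on which $\Gamma_0=\lambda\nu_\pm(v)$. We concatenate three homotopies.

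Choose $\varphi:J\to[0,1]$ vanishing near $\partial J$, non--decreasing on $J_+$, non--increasing on $J_-$ and equal to $1$ in between. Let $\Rot$ denote rotation about the third axis, and consider
$$\Rot(4\pi s\varphi(t))\,\Gamma_0(t).$$
On $J_\pm$ this equals $\lambda\nu_\pm(v\pm4\pi s\varphi)$, whose argument has positive derivative. In between, it is a rigid rotation of $\Gamma_0$. So it is convex, and $\ell$ is unchanged.

On $J_+$ the curve is now $\lambda\nu_+(v)$, with $v$ increasing by more than $4\pi$. Interpolate the pair $(\lambda,v)$ linearly, relative to the ends of $J_+$, to achieve the following on an interior subinterval $J''$: $\lambda=1$, and $v$ is affine and increases by $4\pi$. On $J''$ the curve is the circle $e^{iv}$ in the plane $\{\ell=1\}$.

Choose $J'$ in the interior of $J''$ so that $v$ increases by $5\pi/2$ on $J'$, and by more than $\pi$ on one component of $J''\setminus J'$. By $(*)$, there is a density $\varrho\geq0$ that vanishes on $J'$, equals $1$ near $\partial J''$ and satisfies $\int\varrho e^{iv}dv=0$. Deform the circle inside $\{\ell=1\}$ through the curves of density $1-s+s\varrho$. On $J'$ these are circles of radius $1-s$ traversed at constant angular speed, which gives (c).

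The last two homotopies only move points within $\{\ell>0\}$, so (b) holds.
\end{proof}

\section{The Periodic Model}\label{sec:model}

In this section we deform the translation--invariant Engel structure
$$\langle\partial_t,\gamma(t)\rangle,\qquad\gamma(t)=(1,t,t^2),$$
on $\R^3\times\R$ until every orbit has a loop. A function or vector field on $\R^3$ is \textbf{periodic} if it is $\Z^3$--invariant. A diffeomorphism is periodic if it commutes with the translations in $\Z^3$.

\begin{theorem}\label{thm:model}
There exist constants $R>1>r_*>0$, a smooth family of periodic diffeomorphisms $\phi_{s,t}$, $(s,t)\in[0,1]\times\R$, and a family of convex curves $X_s(x,\cdot):\R\to\R^3$, periodic in $x\in\R^3$, with the following properties. Writing $\xi_s(x,t)=d\phi_{s,t}(x)\,X_s(x,t)$:
\begin{itemize}
\item[a.] $\phi_{s,t}=\Id$ if $s=0$ or $t\leq-R$, and $\phi_{s,t}$ is independent of $t$ for $t\geq R-1$.
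\item[b.] $\xi_s(x,t)=\gamma(t)$ if $s=0$ or $|t|\geq R$.
\item[c.] For every $x$, the curve $\xi_1(x,\cdot)$ has a loop on $[R-r_*,R]$.
\item[d.] The first component of $\xi_s(x,t)$ is everywhere positive.
\end{itemize}
\end{theorem}

Here $t\mapsto\phi_{s,t}(x)$ are the orbits of the deformed line field. The plane field is described by $X_s$ in flow coordinates, and by $\xi_s$ in the original ones. Property (d) is needed only for the $C^0$--control of the plane field.

\subsection{Ascending vector fields}

A continuous periodic vector field $X$ is \textbf{ascending} if $dh(X)>0$ for some smooth $h:\R^3\to\R$ such that $h-x_1$ is periodic. This condition is $C^0$--open, and it is invariant under periodic diffeomorphisms. We will use a form of S.~Schwartzman's criterion for cross--sections \cite{Sc}.

\begin{lemma}\label{lem:asc}
A smooth periodic vector field is ascending if $x_1$ is unbounded from above on each of its forward orbits.
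\end{lemma}
\begin{proof}
Let $f_u$ be the flow. By compactness of $\R^3/\Z^3$, there is a uniform time within which every orbit gains at least $1$ in $x_1$. Iterating, we find $u_0>0$ such that $x_1\circ f_{u_0}>x_1$ everywhere. Take $h=u_0^{-1}\int_0^{u_0}x_1\circ f_u\,du$.
\end{proof}

\subsection{Shears}

We use the positively oriented linear coordinates
$$\sigma=x_1+x_3,\qquad\zeta=x_1-x_3+2ix_2.$$
Then $2x_1=\sigma+\re\zeta$, and
$$\gamma(t)=(1+t^2)\,(1,e^{i\theta}),\qquad\theta=\theta(t)=2\arctan t\in(-\pi,\pi).$$
The point of this chart is that in it the tangent of $\gamma$ turns by much more than $\pi$. Fix $\theta_0=23\pi/24$ and $T=\tan(\theta_0/2)$.

\begin{definition}
A smooth map $c:\R/\Z\times(-\pi,\pi)\to\C$ is \textbf{admissible} if $\partial_\theta c=i\rho e^{i\theta}$ with $\rho\geq0$, and
$$c(\sigma,\theta)=e^{i\theta}+\mu_\pm(\sigma)\quad\text{for }\pm\theta\geq\theta_0,\qquad\text{where }\int_0^1\mu_\pm=0.$$
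It is \textbf{strictly admissible} if moreover $\rho>0$.
\end{definition}

Admissible maps form a convex set. To an admissible $c$ we associate
$$X^c(x,t)=(1+t^2)\big(1,c(\sigma,\theta(t))\big),\qquad\psi^c_\pm(\sigma,\zeta)=\Big(\sigma,\ \zeta-\int_0^\sigma\mu_\pm\Big).$$
The shears $\psi^c_\pm$ are periodic, because $\mu_\pm$ has mean zero. They satisfy
\begin{equation}\label{eq:ends}
X^c(\cdot,t)=(\psi^c_\pm)^*\gamma(t)\qquad\text{for }\pm t\geq T.
\end{equation}
If $c$ is strictly admissible, the curves $X^c(x,\cdot)$ are convex.

Let a bar denote the mean over $\sigma$. Since $\partial_\theta\re\bar c=-\bar\rho\sin\theta$ and $\bar c(\pm\theta_0)=e^{\pm i\theta_0}$, we have
\begin{equation}\label{eq:mean}
1+\re\bar c(\theta)\geq1+\cos\theta_0>0\qquad\text{for }|\theta|\leq\theta_0.
\end{equation}
For the other values of $\theta$, the left side equals $1+\cos\theta>0$. Along an orbit of $X^c(\cdot,t)$, the function $2x_1$ gains $1+\re\bar c$ each time $\sigma$ gains $1$. Hence every field $X^c(\cdot,t)$ is ascending.

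We next define two angular windows, and two arcs that cover $\R/\Z$:
$$W_\pm=\pm\tfrac\pi4+\big[-\tfrac{2\pi}3,\tfrac{2\pi}3\big],\qquad S_+=\big[-\tfrac1{10},\tfrac6{10}\big],\qquad S_-=S_++\tfrac12.$$
Each window is longer than $\pi$, so it can hold a graftable arc. Their intersection $[-\frac{5\pi}{12},\frac{5\pi}{12}]$ is shorter than $\pi$, and this leaves room to satisfy the condition on the means.

\begin{lemma}\label{lem:windows}
There is an admissible map $c^0$ that vanishes on $\Omega=(S_+\times W_+)\cup(S_-\times W_-)$. Given disjoint closed arcs $S'_\pm\subset S_\pm$, there are also $\lambda>0$ and a strictly admissible map $c^*$ with
$$c^*(\sigma,\theta)=\lambda e^{\pm i\pi/4}\big(\kappa(\theta\mp\tfrac\pi4)-\kappa(\mp\tfrac\pi4)\big)\qquad\text{on }S'_\pm\times W_\pm.$$
\end{lemma}
\begin{proof}
In both cases we set $c=\int_0^\theta i\rho e^{i\vartheta}d\vartheta$, with $\rho\geq0$ and $\rho=1$ for $|\theta|\geq\theta_0$. Admissibility then amounts to
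\begin{equation}\label{eq:closing}
\int_0^1\!\!\int_0^{\theta_0}\rho e^{i\theta}\,d\theta\,d\sigma=e^{11\pi i/24},\qquad\int_0^1\!\!\int_{-\theta_0}^{0}\rho e^{i\theta}\,d\theta\,d\sigma=e^{-11\pi i/24}.
\end{equation}
Start with a density whose integral over $\{|\theta|\leq\theta_0\}$ is very small. For $c^0$, take it to vanish on $\Omega$. For $c^*$, take it positive and equal to $\lambda\rho_\kappa(\theta\mp\pi/4)$ on $S'_\pm\times W_\pm$, with $\lambda$ small.

The open rectangle $\{\sigma\notin S_+,\ 10\pi/24<\theta<\theta_0\}$ misses $\Omega$. It supports two non--negative bump functions, one concentrated at an angle below $11\pi/24$ and the other at an angle above it. Their integrals against $e^{i\theta}$ span a cone containing $e^{11\pi i/24}$ in its interior. Adding positive multiples of them to $\rho$ therefore achieves the first equation in \eqref{eq:closing}. The second one is symmetric.
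\end{proof}

\subsection{Four consecutive copies}\label{ssec:four}

To obtain Property (d), we will graft only inside small disjoint blocks. Four systems of blocks, placed at different times, will suffice to meet every orbit.

Let $\Pi\in SL_3(\Z)$ be the matrix with $\gamma(t+1)=\Pi\gamma(t)$; note that $x_1\circ\Pi=x_1$. Fix an integer $n>2T$, and put $t_j=jn$ for $j=0,\dots,3$ and $R=t_3+T+2$. Given admissible maps $c_0,\dots,c_3$, define
$$H_0=\Id,\qquad F_j=(\psi_-^{c_j})^{-1}\circ\Pi^{-t_j}\circ H_j,\qquad H_{j+1}=\Pi^{t_j}\circ\psi_+^{c_j}\circ F_j.$$
The $H_j$ are periodic diffeomorphisms. Each $F_j$ descends to $\R^3/\Z^3$, and pull--back by $F_j$ preserves ascending fields. Set
\begin{equation}\label{eq:glue}
X(\cdot,t)=F_j^*X^{c_j}(\cdot,t-t_j)\qquad\text{for }|t-t_j|\leq T.
\end{equation}
On the five complementary intervals, set $X(\cdot,t)=H_0^*\gamma(t),\dots,H_4^*\gamma(t)$, in this order. By \eqref{eq:ends}, this is a smooth family of ascending fields. Its curves are convex if the $c_j$ are strictly admissible.

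We now choose the $c_j$. The order of the choices matters.

\underline{The walls.} Fix an integer $m$ with $4/m<1+\cos\theta_0$. For $|a|<1/10$, consider the $\Z^3$--invariant union of planes
$$\Sigma_a=\{\sigma\in a+\tfrac12\Z\}\cup\{\re\zeta\in a+\tfrac1m\Z\}\cup\{\im\zeta\in a+\tfrac1m\Z\}.$$
Let $F_j^0$ be the maps obtained from $c_0=\dots=c_3=c^0$. Suppose that the four sets $(F_j^0)^{-1}(\Sigma_{a_j})$ have a common point. Then $(a_0,\dots,a_3)$ lies in a rational translate of the image of one of finitely many smooth maps $\R^3\to\R^4$. These translates form a null set, and we fix $(a_0,\dots,a_3)$ outside it. By compactness, there is $w\in(0,\frac1{4m})$ such that
\begin{equation}\label{eq:cover}
\max_j\dist(F_j^0(x),\Sigma_{a_j})>3w\qquad\text{for all }x,
\end{equation}
where distances are Euclidean in $(\sigma,\zeta)$.

\underline{The blocks.} The components of $\{\dist(\cdot,\Sigma_{a_j})\geq w\}$ are compact rectangular \emph{blocks}. Choose a smooth periodic cut--off $\chi_j$, supported in their interiors, that equals $1$ where $\dist(\cdot,\Sigma_{a_j})\geq2w$. Modulo $\Z$, the $\sigma$--range of a block is one of
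$$S'_{j,+}=[a_j+w,\,a_j+\tfrac12-w],\qquad S'_{j,-}=S'_{j,+}+\tfrac12.$$

\underline{The curves.} Let $c_j^*$ be given by Lemma \ref{lem:windows} for these two arcs, and set
$$c_j=(1-\varepsilon)c^0+\varepsilon c_j^*.$$
These maps are strictly admissible. We take $\varepsilon>0$ so small that $\varepsilon|c_j^*|\leq w$ and that each $F_j$ is within $w$ of $F_j^0$. By \eqref{eq:cover}, the eight open sets
$$U_{j,\pm}=F_j^{-1}\big(\{\dist(\cdot,\Sigma_{a_j})>2w,\ \sigma\in S'_{j,\pm}\}\big)$$
cover $\R^3/\Z^3$.

On the region $\{\sigma\in S'_{j,\pm},\ \theta(t)\in W_\pm\}$, the curve $X^{c_j}(x,\cdot)$ does not depend on $x$. Up to scaling and reparametrization, it is the image of $(1,\kappa)$ under an element of $G$. It is thus a graftable arc $\Gamma^{j,\pm}_0$. Using Lemma \ref{lem:graft}, we define
$$X^j_s(x,t)=\Gamma^{j,\pm}_{s\chi_j(x)}(t)$$
on these two regions, and $X_s^j=X^{c_j}$ elsewhere. This family is smooth, and its curves are convex for $s<1$.

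\begin{lemma}\label{lem:notrap}
For all $s\in[0,1]$ and all $t$, the vector field $X^j_s(\cdot,t)$ is ascending.
\end{lemma}
\begin{proof}
Fix $s$ and $t$. We may assume that $\theta=\theta(t)\in W_+\cup W_-$, since otherwise the field is $X^{c_j}(\cdot,t)$.

The planes $\{\sigma\in a_j+\frac12\Z\}$ cut $\R^3$ into layers, and the field crosses these planes upwards. Each layer has a sign $\pm$, that of the arc $S'_{j,\pm}$ which it contains, and it lies over $S_\pm$. Call the layer \emph{active} if $\theta\in W_\pm$. Outside the interiors of the blocks of the active layers, the field is a positive multiple of $(1,c_j(\sigma,\theta))$.

Consider an active layer. There $c^0=0$, and hence $|c_j|\leq w$. An orbit segment in the layer that avoids the interiors of the blocks therefore changes $\zeta$ by at most $w/2$. Distinct blocks are at distance at least $2w$. It follows that an orbit meets at most one block of the layer. If it meets one, then while in the layer it stays in the square column of side $1/m$ around that block. In either case, $\re\zeta$ changes by at most $1/m$ within the layer.

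We claim that every orbit leaves the layer. Otherwise there is a bounded forward orbit. Since $\sigma$ increases at a fixed rate outside the interior of the slab $\{\sigma\in S'_{j,\pm}\}$, this orbit eventually stays in the slab. There it is an orbit of
$$x\longmapsto\Gamma^{j,\pm}_{s\chi_j(x)}(t),$$
which is a smooth nowhere vanishing field on all of $\R^3$. By Lemma \ref{lem:graft}(b), the form $\ell$ has constant sign on this field. If the sign is not zero, $\ell$ is unbounded along the orbit. If it is zero, the field is tangent to the planes $\{\ell=\mathrm{const}\}$. But, by the Poincar\'e--Bendixson theorem, a nowhere vanishing field on a plane has no bounded forward orbit. This proves the claim.

So every orbit crosses all the subsequent layers. Across an inactive layer, $\re\zeta$ changes by $\re\int c_j\,d\sigma$. Across an active layer, the change differs from this integral by at most $1/m+w/2\leq2/m$. By \eqref{eq:mean}, across two consecutive layers $2x_1=\sigma+\re\zeta$ gains at least
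$$1+\re\bar c_j(\theta)-4/m\ \geq\ 1+\cos\theta_0-4/m\ >\ 0.$$
Lemma \ref{lem:asc} now applies.
\end{proof}

\subsection{The proof of Theorem \ref{thm:model}}

The homotopy $X_s$ is the concatenation of three stages.

\emph{Shearing.} In \eqref{eq:glue}, move the four admissible maps linearly from $e^{i\theta}$ to $c_j$. This stage starts at $X=\gamma$.

\emph{Grafting.} Keep the $F_j$ and $H_j$ fixed, and replace $X^{c_j}$ by $X^j_s$ in \eqref{eq:glue}.

The fields $X(\cdot,t)$, $|t|\leq R$, occurring in these two stages form a compact set, if we include the degenerate end $s=1$ of the grafting. They are all ascending, by Lemma \ref{lem:notrap}. Hence there is $\eta>0$ such that every continuous periodic field within $\eta$ of one of them is ascending. We also take $\eta$ so small that $d(x_1\circ H_4)$ is positive on all fields within $\eta$ of some $H_4^*\gamma(t)$.

We stop the grafting at a time $s<1$ close to $1$. By Lemma \ref{lem:graft}(c), every curve over $U_{j,\pm}$ then has a loop at the beginning of a fixed interval $J_{j,\pm}$, and its image on $J_{j,\pm}$ has diameter less than $\eta/6$.

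\emph{Gathering.} The sets $U_{j,\pm}\times J_{j,\pm}$ are pairwise disjoint. Apply Lemma \ref{lem:gather} with $Z=C=\R^3/\Z^3$ and $[a,b]=[-R,R]$. Choose $r=r_*$ so small that the curves move by less than $\eta$ in total.

We have obtained a homotopy $X_s$ of convex families, all of whose fields $X_s(\cdot,t)$ are ascending. Every curve of $X_1$ has a loop on $[R-r_*,R]$. Let $\psi_s$ be the diffeomorphism $H_4$ at time $s$. It varies only in the first stage, and we parametrize the homotopy so that it is smooth in $s$. Then $X_s=\gamma$ for $t\leq-R$, and $X_s=\psi_s^*\gamma$ for $t\geq R$.

It remains to construct $\phi_{s,t}$. Choose a smooth $\beta:\R\to[0,1]$ that vanishes for $t\leq-R$ and equals $1$ for $t\geq R-1$. Put $\phi'_{s,t}=\psi_{s\beta(t)}$. On the closed set of parameters
$$\Delta=\{s=0\}\cup\{t\leq-R\}\cup\{t\geq R-1\},$$
the function $x_1\circ\phi'_{s,t}$ has positive derivative along $X_s(\cdot,t)$. The condition $dh(X_s(\cdot,t))>0$ is convex in $h$ and open in $(s,t)$. A partition of unity in $(s,t)$ therefore gives a smooth family $h_{s,t}$ satisfying it, with $h_{s,t}-x_1$ periodic and $h_{s,t}=x_1\circ\phi'_{s,t}$ on $\Delta$.

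The functions $h'_{s,t}=h_{s,t}\circ(\phi'_{s,t})^{-1}$ have no critical points, and they equal $x_1$ on $\Delta$. Following Moser's method, integrate in $s$ the periodic vector field
$$-(\partial_sh'_{s,t})\,\nabla h'_{s,t}/|\nabla h'_{s,t}|^2.$$
This yields periodic diffeomorphisms $\Theta_{s,t}$ with $h'_{s,t}\circ\Theta_{s,t}=x_1$, and with $\Theta_{s,t}=\Id$ on $\Delta$. Set $\phi_{s,t}=\Theta_{s,t}^{-1}\circ\phi'_{s,t}$. Properties (a), (b) and (c) hold by construction. Property (d) holds because $x_1\circ\phi_{s,t}=h_{s,t}$.\hfill$\Box$

\section{Shells and Their Filling}\label{sec:fill}

In this section we solve the extension problem in a box. We first use the model to create loops in an arbitrary convex family, and then use these loops to absorb the non--convex parts.

\begin{definition}
A \textbf{shell} is a marked structure on a box $Z\times(0,1)$ given by a family of formal curves that is convex outside a compact set.
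\end{definition}

\begin{theorem}\label{thm:fill}
For every Riemannian metric on the box and every constant $\delta>0$, a shell admits a compactly supported $\delta$--small homotopy to a holonomic marked structure.
\end{theorem}

\subsection{Creating loops}

\begin{proposition}\label{prop:loops}
Let $A=\Fr(X)$ be a family of convex curves on a box $Z\times[a,b]$ with a Riemannian metric. Let $C\subset Z$ be compact and let $\delta>0$. For all small $r>0$, there is a $\delta$--small homotopy through holonomic marked structures such that:
\begin{itemize}
\item[a.] It has compact support in $Z\times(a,b]$.
\item[b.] On $Z\times[b-r,b]$, the line field remains $\langle\partial_t\rangle$, and the structures are given by convex curves whose frame at $b$ is $A(z,b)$.
\item[c.] At the end, the curves over $C$ have a loop on $[b-r,b]$.
\end{itemize}
\end{proposition}
\begin{proof}
Everything takes place over a fixed compact neighbourhood of $C$, so we may use the Euclidean metric. Let $d=\dim Z$, and fix times $a<t_0<\dots<t_d<b$. We choose, in this order, a small $\varepsilon>0$, a fine cover of $C$, a large $N$ and a small $r$.

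\underline{Freezing the coefficients.} For a point $z_0$ and an index $j$, put
$$B=\big(X,\ \varepsilon\dot X,\ \tfrac12\varepsilon^2\ddot X\big)(z_0,t_j)\in G,\qquad t=t_j+\varepsilon\tau.$$
By Taylor's formula, $X(z_0,t)=B\gamma(\tau)+o(\varepsilon^2)$ in the $C^2$--norm on $|\tau|\leq R+2$. Moreover, $\|B^{-1}\|=O(\varepsilon^{-2})$. Both estimates are uniform in $z_0$. Thus, for small $\varepsilon$, the curve $B^{-1}X(z_0,t_j+\varepsilon\tau)$ is as $C^2$--close to $\gamma(\tau)$ as we wish. Once $\varepsilon$ is fixed, the same holds for $B^{-1}X(z,t_j+\varepsilon\tau)$, for all $z$ within a uniform distance of $z_0$.

Take a sufficiently fine cubical grid in $\R^d$. For $j=0,\dots,d$, let the $j$--th grid be its translate by $j/(d+1)$ times the diagonal of a cube. No point lies on the walls of all $d+1$ grids. Hence the open cubes $O$ of these grids that meet $C$ cover $C$, and so do slightly smaller concentric open cubes $U\subset O$.

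Let $O$ be such a cube in the $j$--th grid, and let $B$ be the matrix associated to its centre and to $t_j$. We work in $O\times\{|\tau|\leq R+2\}$; these sets are pairwise disjoint. Linear interpolation, cut off in $z$ and by a fixed function of $\tau$, deforms $X$ through convex families until
$$X=B\gamma(\tau)\qquad\text{on }O'\times\{|\tau|\leq R+1\},$$
where $O'$ is an open cube with $\overline U\subset O'$ and $\overline{O'}\subset O$. This homotopy is as small as we wish.

\underline{Inserting the model.} Use the leaf coordinate $x=B^{-1}p$, in which the plane field is $\langle\partial_\tau,\gamma(\tau)\rangle$. Let $\chi=\chi(x,y)$ be a smooth cut--off with compact support in $O'$ and equal to $1$ on $U$. Define
$$\Phi_s(x,y,\tau)=\big(N^{-1}\phi_{s\chi,\tau}(Nx),\ y,\ \tau\big).$$
The maps $\phi_{s,\tau}-\Id$ are periodic, so they are bounded together with their derivatives. Therefore $\Phi_s-\Id$ and its $\tau$--derivative are $O(1/N)$. Also, the $x$--derivative of the first component of $\Phi_s$ is
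$$D_s=d\phi_{s\chi,\tau}(Nx)+O(1/N),$$
and this estimate may be differentiated in $\tau$. For large $N$, the map $\Phi_s$ is thus a local diffeomorphism on each slice $\R^3$, and it is the identity outside $\operatorname{supp}\chi$. So it is a diffeomorphism of $O'\times\{|\tau|\leq R+1\}$.

Define the line field $\SY_s=\langle(\Phi_s)_*\partial_\tau\rangle$. Let the plane field at $\Phi_s(x,y,\tau)$ be spanned by $\SY_s$ and $\xi_{s\chi}(Nx,\tau)$. By Theorem \ref{thm:model}(a,b), nothing changes where $s\chi=0$ or $|\tau|\geq R$. In the box given by $\Phi_s$, the curves of this plane field are
$$D_s^{-1}\,\xi_{s\chi}(Nx,\tau)=X_{s\chi}(Nx,\tau)+O(1/N),$$
where $X_{s\chi}$ is the model family and the error is measured in the $C^2$--norm in $\tau$. They are convex for large $N$. We have thus defined a homotopy of holonomic marked structures.

The line field moves by $O(1/N)$. In the coordinate $p$, the other generator of the plane field is
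\begin{equation}\label{eq:small}
B\xi=\xi^1\,X(z_0,t_j)+O(\varepsilon).
\end{equation}
Here the first component $\xi^1$ has a positive lower bound, by Theorem \ref{thm:model}(d). Neither this bound nor the constant in $O(\varepsilon)$ depends on the grid or on $N$. So this homotopy is also as small as we wish.

\underline{Gathering.} The flow of the final line field gives new box coordinates on $Z\times[a,b]$, which we normalize to agree with the old ones near $t=b$. They are $O(1/N)$--close to the old ones in $C^0$.

For each cube, let $U^*\subset Z$ be the open set of orbits that pass through $U\times\{\tau=-R\}$. For large $N$, the sets $U^*$ cover $C$. Each orbit in $U^*$ has a loop at the beginning of the interval $J=\{R-r_*\leq\tau\leq R+1\}$, and the sets $U^*\times J$ are pairwise disjoint. Lemma \ref{lem:gather}, applied in the new coordinates, now gives (a), (b) and (c).

It remains to check that this last homotopy is small. Over $J$ the line field is $\langle\partial_t\rangle$, so along each orbit the old and new descriptions of the curve differ by a constant linear map. Also $\xi^1\equiv1$ on $J$, because the loop is $\Fr(\gamma)(R)\Lambda_{r_*}(\tau-R)e_1$. By \eqref{eq:small}, the curve has diameter $O(\varepsilon)$ on $J$, measured in the old coordinates. The first part of Lemma \ref{lem:gather} therefore moves the plane field by $O(\varepsilon)$, independently of $N$. The second part moves it by $O(r)$, and $r$ is chosen last.
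\end{proof}

\subsection{The proof of Theorem \ref{thm:fill}}

Let $A$ define the shell. Choose compact sets $C\subset\operatorname{int}C'\subset C'\subset Z$ and $[a,b]\subset(0,1)$, so that $A$ is convex near the closure $P$ of the complement of $C\times[a,b]$. Fix a small $r_1\in(0,1)$.

Let $\beta:[0,r_1]\to[0,1]$ vanish near $0$ and equal $1$ near $r_1$. For $g\in G$, let $L_g$ be the frame of the curve
$$\Lambda_{r_1}(t)e_1+\beta(t)\,(g-\Id)\big(1,\ t-r_1,\ \tfrac12(t-r_1)^2\big)^T,\qquad t\in[0,r_1].$$
Then $L_{\Id}=\Lambda_{r_1}$, $L_g(0)=\Id$ and $L_g(r_1)=g$. There is an open neighbourhood $\SU$ of $\Id$ such that, for $g\in\SU$, this curve is convex and lies within $r_1$ of $e_1$.

Choose a subdivision $a=b_0<\dots<b_n=b$ with
\begin{equation}\label{eq:fine}
A(z,b_k)^{-1}A(z,t)\in\SU\qquad\text{for }z\in C',\ t\in[b_k,b_{k+1}].
\end{equation}
Apply Lemma \ref{lem:slice} successively to the sets $C\times\{b_k\}$, relative to $P$, with homotopies so small that \eqref{eq:fine} persists. Now $A$ is convex on each $Z\times[b_k-\eta,b_k]$, for some small $\eta>0$.

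In these layers, for $k<n$, apply Proposition \ref{prop:loops} with the compact set $C'$, with $\delta/2$ in place of $\delta$, and with $r<r_1$. The resulting structure is holonomic outside the sets $C\times[b_k,b_{k+1}-\eta]$.

Fix $k$, write $b'=b_{k+1}-\eta$, and denote concatenation by $*$. For $z\in C'$, put $g_0=A(z,b_k)$. The formal curve on $[b_k-r,b']$ is now $g_0\Lambda_r*A|_{[b_k,b']}$. We deform it in two steps:
\begin{align*}
&g_0\Lambda_{r'}*A|_{[b_k,b']},&&r'\text{ running from }r\text{ to }r_1,\\
&g_0L_{g_0^{-1}A(z,u)}*A|_{[u,b']},&&u\text{ running from }b_k\text{ to }b'.
\end{align*}
Here each $\Lambda_{r'}$ is traversed once, and all curves are brought to $[b_k-r,b']$ by \eqref{eq:repar}.

This homotopy is continuous in $z$ and fixes the end frames. It always ends at a convex curve, and it runs through convex curves if $A|_{[b_k,b']}$ is convex. Stop it at time $\chi(z)$, where $\chi$ is a cut--off supported in $C'$ and equal to $1$ on $C$. For $z\notin C$ the initial curve was convex, so the resulting curve is convex for every $z$. Doing this for each $k$ gives a holonomic marked structure.

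During this last homotopy the line field is fixed, and the underlying curves stay in $g_0\{v:|v-e_1|\leq r_1\}$. The matrices $g_0$ range over a compact subset of $G$ that does not depend on $r_1$. So the total homotopy is $\delta$--small if $r_1$ was chosen small enough.\hfill$\Box$

\section{Reducing to Shells}\label{sec:red}

In this section we globalize Theorem \ref{thm:fill}. Each filling changes the line field, so we need domains that remain flowboxes after any $C^0$--small change of it.

\begin{theorem}\label{thm:red}
Let $(\SY_0,\jet_0)$ be a marked structure on $(V,\SF)$ that is holonomic near a closed set $P$, and let $\delta:V\to(0,\infty)$ be continuous. There is a $\delta$--small homotopy, constant on $\Op(P)$, from $(\SY_0,\jet_0)$ to a holonomic marked structure.
\end{theorem}

\subsection{Lenses}

In a box for $\SY_0$, set $f_\pm=t\pm(1-|z|^2)$. If the box contains the compact set
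$$L=\{f_-\leq0\leq f_+\}=\{|t|\leq1-|z|^2\},$$
we call $L$ a \textbf{lens}. By rescaling the coordinates, every point of $V$ lies in the interior of arbitrarily small lenses. A line field $\SY\subset T\SF$ is \textbf{adapted} to $L$ if it is spanned on $L$ by a vector field $Y$ with $df_+(Y)>0$ and $df_-(Y)>0$. This is a $C^0$--open condition, and $\SY_0$ satisfies it.

\begin{lemma}\label{lem:lens}
If $\SY$ is adapted to $L$, then $\partial L$ is contained in two hypersurfaces transverse to $\SY$, and the interior of $L$ is a box $Z\times(0,1)$ for $\SY$, with $Z$ a ball.
\end{lemma}
\begin{proof}
The hypersurfaces are neighbourhoods of $L\cap\{f_\pm=0\}$ in $\{f_\pm=0\}$. Both $f_+$ and $f_-$ increase along $Y$ at a rate that is bounded below on $L$. Hence the orbit of an interior point enters $L$ through $\{f_+=0,\ |z|<1\}$ and leaves it through $\{f_-=0,\ |z|<1\}$. The transit time is smooth, by transversality. As coordinates, take the $z$--coordinate of the entry point and the elapsed fraction of the transit time.
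\end{proof}

\subsection{Proof of Theorem \ref{thm:red}}

Let $P_0$ be a closed neighbourhood of $P$ near which the structure is holonomic. Choose lenses $L_1,L_2,\dots$ covering $V\setminus P_0$, with compact neighbourhoods $N_k\supset L_k$ that form a locally finite family and miss $P$. After decreasing $\delta$, every line field within $\delta$ of $\SY_0$ is adapted to all the lenses. Put $P_k=P_0\cup L_1\cup\dots\cup L_k$.

Suppose that the structure has been made holonomic near $P_{k-1}$. By Lemma \ref{lem:lens}, $\partial L_k$ is a finite union of compact sets, each contained in a slice of a small box for the current line field. Successive applications of Lemma \ref{lem:slice} make the structure holonomic near $P_{k-1}\cup\partial L_k$.

The interior of $L_k$ is now a shell, and we fill it using Theorem \ref{thm:fill}. The result is holonomic on the whole interior of $L_k$, and it is unchanged outside a compact subset of that interior. So it is holonomic near $P_k$.

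We take the homotopy of the $k$--th step to be supported in $N_k$ and $(2^{-k-1}\min_{N_k}\delta)$--small. The line field then remains adapted to all the lenses, and the induction can continue. By local finiteness, the concatenation of all the steps is a homotopy. It is $\delta$--small, and it is constant on the neighbourhood $V\setminus\bigcup N_k$ of $P$.\hfill$\Box$

\section{Proof of the Main Theorems and Their Corollaries}\label{sec:proof}

We now deduce the results stated in the introduction.

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:folia}}

Theorem \ref{thm:folia} follows from Lemma \ref{lem:marked} and Theorem \ref{thm:red}.

For Theorem \ref{thm:main}, consider a map of pairs $(\D^k,\partial\D^k)\to(\Flags(M),\Engel(M))$, with $k\geq0$. Extend it to $\R^k$ so that it is radially constant outside the disc. The Engel condition is open. Hence, after a homotopy of maps of pairs, we may assume that the family is smooth on $M\times\R^k$ and genuine near
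$$P=M\times(\R^k\setminus\operatorname{int}\D^k).$$
It is then a formal foliated Engel structure for the foliation of $M\times\R^k$ by copies of $M$. Theorem \ref{thm:folia} deforms it into $\Engel(M)$, relative to $\partial\D^k$. Since this holds for every $k$, the inclusion $i$ is a weak homotopy equivalence.\hfill$\Box$

\subsection{Proof of Corollaries \ref{cor:tight} and \ref{cor:dense}}

The first claim of Corollary \ref{cor:tight} is the injectivity of $\pi_0(i)$. The second follows from it, because every formal Engel structure is formally homotopic to an overtwisted one \cite[Corollary 1.3]{PV} and to a loose one \cite[Theorem 1]{CPP}.

One implication of Corollary \ref{cor:dense} is Theorem \ref{thm:folia} with $V=M$ and $P=\emptyset$. Conversely, if $\SD$ is uniformly close to an Engel structure $\SD'$, then some automorphism of $TM$ takes $\SD'$ to $\SD$. It carries the flag and the orientations of $\SD'$ to a formal Engel structure with plane field $\SD$.\hfill$\Box$

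\subsection{The kernel cannot be controlled}\label{ssec:sharp}

The standard contact structure $\xi_0$ on $\NS^3$ is tight \cite{Be}, and it is homotopic as a plane field to a positive overtwisted structure $\xi_1$ \cite{El}. Choose a path of framed plane fields $\xi_t=\langle Y_t,Z_t\rangle$, $t\in\R$, that joins them and is constant near $\{t\leq0\}$ and near $\{t\geq1\}$. On $\NS^3\times\R$, the flag
$$\SW_0=\langle\partial_t\rangle,\qquad\SD_0=\langle\partial_t,\ \cos(t)Y_t+\sin(t)Z_t\rangle,\qquad\SE_0=\SW_0\oplus\xi_t$$
underlies a formal Engel structure that is genuine near $P=\{t\notin(0,1)\}$.

Suppose that an Engel structure agreeing with it near $P$ had its kernel $C^0$--close to $\SW_0$. The holonomy of the kernel would then be a contactomorphism from $\xi_0$ to $\xi_1$, which is impossible. So Theorem \ref{thm:folia}(c) cannot be extended to the line field $\SW$.

\end{document}
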